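\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Segal--Bargmann transform with boundary]{The Segal--Bargmann transform and Boutet de Monvel's theorem for manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be a relatively compact domain with analytic boundary in a real-analytic Riemannian manifold. Its Dirichlet eigenfunctions continue across the boundary, where the classical bound for them is exponential in the frequency $\lambda$. We prove that if the boundary is strictly convex, their $L^2$ norms on a fixed larger domain are $O(\lambda^{1/6})$. The exponent is sharp. It follows that Bargmann's estimate for the continued heat operator, and Boutet de Monvel's continuation theorem for the Poisson operator, hold across the boundary with the same exponential rates as on a closed manifold. Conversely, if the boundary contains no geodesic, one point with a nonpositive principal curvature forces exponential growth in every larger domain, and both statements fail. In $\R^d$, strict convexity is also equivalent to exponentially accurate approximation of the eigenfunctions by real plane waves with polynomially bounded amplitudes.
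\end{abstract}

\maketitle

\section{Introduction}

\subsection{Segal--Bargmann transforms}

The Segal--Bargmann transform of a function $f$ on a Riemannian manifold is the holomorphic continuation of $F=e^{t\Delta/2}f$. On $\R^d$ it satisfies Bargmann's estimate \cite{Ba}
\begin{equation}\label{barg}
|F(x+iY)|\le (2\pi t)^{-d/4}e^{|Y|^2/2t}\|f\|_{L^2}.
\end{equation}
The exponential rate here is the one that the Gaussian weight in the isometry formula cancels. It is what allows $F$ to be read as a wave function on phase space.

Isometry and inversion formulas are known for compact groups and symmetric spaces \cite{H,St1}. For the noncompact type there is the isometry formula of \cite{KOS}. Hall and Mitchell \cite{HM} obtained both formulas on compact quotients $\Gamma\backslash G/K$ with $G$ complex. There $F$ exists only on a tube of finite radius, and the formulas are continued analytically in the radius.

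None of these spaces has a boundary. This paper determines when the continuation theory, with its correct exponential rates, survives the introduction of a Dirichlet boundary.

\subsection{Closed manifolds}

For an open set $U$ in a real-analytic Riemannian manifold, write
\[
T^R(U)=\{\exp_x iY: x\in U,\ |Y|<R\}
\]
for the Grauert tube with its adapted complex structure \cite{GS,LS}. On a closed manifold, continuation to small tubes is governed by a theorem of Boutet de Monvel \cite{BdM}. Proofs are in \cite{Z,St2,Le}.

\begin{theorem}[Boutet de Monvel]\label{bdm}
Let $X$ be a closed real-analytic Riemannian manifold of dimension $k$. For small $r>0$ and all $s$, the continuation of $e^{-r\sqrt{-\Delta}}f$ defines an isomorphism from $H^s(X)$ onto the space of holomorphic functions on $T^r(X)$ with boundary values in $H^{s+(k-1)/4}$.
\end{theorem}

In particular, a normalized eigenfunction of frequency $\lambda$ is bounded at $\exp_xiY$ by a power of $\lambda$ times $e^{\lambda|Y|}$. This gives \eqref{barg} on a small tube for $t\le1$, with another power of $t$.

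\subsection{Manifolds with boundary}

Let $M$ be a real-analytic Riemannian manifold of dimension $d\ge2$. Let $\Omega\subset M$ be the interior of a compact connected domain with nonempty real-analytic boundary $\Sigma$. Let $\nu$ be the outward normal and $\mathrm{II}$ the second fundamental form, with the sign that makes it positive for a Euclidean ball. We call $\Sigma$ \emph{strictly convex} if $\mathrm{II}$ is positive definite at every point. Functions of $\Delta$ refer to the Dirichlet Laplacian of $\Omega$. We fix a real orthonormal basis of $L^2(\Omega)$ with
\[
-\Delta\phi_j=\lambda_j^2\phi_j,\qquad \phi_j|_\Sigma=0 .
\]

By elliptic theory \cite{MN}, the $\phi_j$ continue to a fixed neighborhood of $\overline\Omega$, with bounds of the form $e^{C\lambda_j}$. Such bounds imply neither \eqref{barg} nor an analog of Theorem \ref{bdm}, both of which need zero exponential growth at real points. Toth and Zelditch \cite{TZ} noted that the Grauert tube theory had not been studied in the presence of a boundary. They proved bounds $e^{C\lambda_j}$ for the continued Cauchy data of plane domains and asked for precise growth rates. Our main result is the following.

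\begin{theorem}[Extension Theorem]\label{main}
Suppose that $\Sigma$ is strictly convex. There are a neighborhood $U$ of $\overline\Omega$ in $M$ and positive constants $R,C,p$ such that every $\phi_j$ is holomorphic on $T^R(U)$ and
\begin{align}
\|\phi_j\|_{L^2(U)}&\le C\lambda_j^{1/6},\label{sixth}\\
|\phi_j(\exp_xiY)|&\le C\lambda_j^{p}e^{\lambda_j|Y|}\qquad(x\in U,\ |Y|<R).\label{tube}
\end{align}
The normal derivative $\partial_\nu\phi_j$ satisfies the bound \eqref{tube} on the Grauert tube $T^R(\Sigma)$ of the induced metric of $\Sigma$.
\end{theorem}

The exponent $1/6$ is attained on the unit disk. Take $J_k(\lambda r)\cos k\theta$, with $\lambda\sim k$ the first zero of $J_k$. Its squared norm on the disk is $\frac\pi2J_k'(\lambda)^2\asymp k^{-4/3}$, and its squared norm on a fixed exterior annulus is $\asymp k^{-1}$ \cite{W}. The same functions show that the exponential rate for $\partial_\nu\phi_j$ is sharp. We have not optimized $p$.

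Strict convexity is also necessary.

\begin{theorem}[Characterization Theorem]\label{char}
Suppose that $\Sigma$ contains no geodesic segment of $M$. The following are equivalent, where $U$ denotes some neighborhood of $\overline\Omega$.
\begin{enumerate}
\item[(a)] $\Sigma$ is strictly convex.
\item[(b)] \textbf{Bargmann's estimate.} There are $U,R,C,p$ such that for $0<t\le1$ and $f\in L^2(\Omega)$, the function $F=e^{t\Delta/2}f$ is holomorphic on $T^R(U)$ and
\[
|F(\exp_xiY)|\le Ct^{-p}e^{|Y|^2/2t}\|f\|_{L^2(\Omega)}.
\]
\item[(c)] \textbf{Boutet de Monvel's continuation property.} There are $U,R$ such that for $0<r<R$ and $f\in L^2(\Omega)$, the function $e^{-r\sqrt{-\Delta}}f$ extends holomorphically to $T^r(U)$.
\item[(d)] $\|\phi_j\|_{L^2(U)}=O(\lambda_j^{1/6})$ for some $U$.
\item[(e)] $\|\phi_j\|_{L^2(U)}\le e^{o(\lambda_j)}$ for some $U$.
\end{enumerate}
If $M=\R^d$, these are also equivalent to:
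\begin{enumerate}
\item[(f)] \textbf{Approximation by real plane waves.} There are $c,C,p>0$ and functions $h_j$ with $\|h_j\|_{L^1(S^{d-1})}\le C\lambda_j^p$ such that
\[
\sup_{x\in\Omega}\Big|\phi_j(x)-\int_{S^{d-1}}e^{i\lambda_jx\cdot\omega}h_j(\omega)\,d\omega\Big|\le Ce^{-c\lambda_j}.
\]
\end{enumerate}
\end{theorem}

The hypothesis on geodesics holds for every domain in $\R^d$ or in a symmetric space of noncompact type. Indeed, by analyticity a segment in $\Sigma$ would extend to a complete geodesic in the compact set $\Sigma$. Some such hypothesis is needed, as a hemisphere shows. We do not classify the boundaries that contain geodesics.

Convexity alone is not enough. For $\{x^4+y^4<1\}$, every neighborhood of the closure carries a sequence of exponentially large eigenfunctions.

The closest earlier results concern domains where variables separate. Answering a question of Khavinson, Gardiner and Render \cite{GR} proved that if $\Omega$ is a ball, a harmonic function on $\Omega\times(-a,a)$ vanishing on the lateral boundary extends to $\R^d\times(-a,a)$. Theorem \ref{main} shows that extension with no loss of height holds for every strictly convex cross-section, on $U\times(-a,a)$ with $U$ independent of $a$. (Expand the function as $\sum(b_je^{\lambda_j\tau}+b_j'e^{-\lambda_j\tau})\phi_j$. The coefficients are $O(e^{-a'\lambda_j})$ for every $a'<a$.) Whether billiard eigenfunctions can be built from real plane waves was discussed by Berry \cite{Be} and by Gutkin \cite{Gu}, who pointed to nonconvexity as a semiclassical obstruction. The equivalence of (a) and (f) answers a quantitative form of this question.

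In Section \ref{sb} we also extend the inversion, isometry and surjectivity theorems of \cite{HM} to domains in flat spaces and spaces of the complex type. The isometry formula acquires a boundary term.

\subsection{Remarks on the methods}

Continuing $\phi_j$ outward means solving an elliptic Cauchy problem from $\Sigma$. Tangential frequencies above $\lambda$ grow exponentially, so one must show that they are almost absent. For smooth hypersurfaces, exterior mass estimates such as those of \cite{CHT} control the frequencies beyond $\lambda+\lambda^{1/3+\epsilon}$. We use convexity on the inner side of $\Sigma$, in an estimate of Agmon type \cite{Ag}, to get exponential decay starting at $\lambda$ itself.

On the outer side, at distance $n$ from $\Sigma$, convexity moves the unstable range up to $\lambda(1+cn)$. Meanwhile the variable coefficients move frequencies by only about $\lambda n^{3/2}$. A weight whose threshold is $\lambda(1+n^{5/4})$ separates the two. Energies with decreasing analytic weights are a standard tool for weakly hyperbolic equations \cite{CDS}. The moving threshold is what gives a polynomial bound here. A Rellich multiplier then gives the sharp power.

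The converse rests on the fact that all $\phi_j$ vanish on the complexification of $\Sigma$. If $\Sigma$ is not strictly convex, some geodesic through $\Omega$ meets this complexification at a nonreal time. On the other hand, (e) forces the Poisson kernel to be singular along the whole complex geodesic. This is an elementary case of the propagation of holomorphic extendability along complex curves \cite{HaT}.

\section{Set-up}\label{setup}

We use two classical facts.

First, apply boundary analyticity \cite{MN} to the harmonic function $e^{\lambda_j\tau}\phi_j(x)$ on $\Omega\times(-1,1)$. This gives a complex neighborhood of $\overline\Omega$, independent of $j$, on which $\phi_j$ is holomorphic and
\begin{equation}\label{apriori}
|\phi_j|\le Ce^{\lambda_j}.
\end{equation}
We take all neighborhoods $U$ connected, and all tubes inside this complex neighborhood. By \eqref{apriori}, it is enough to prove our estimates for large $\lambda_j$.

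Second, $\Delta+\partial_\tau^2$ has Hadamard's local fundamental solution \cite{Had}:
\begin{equation}\label{had}
E(x,\tau;y)=A\,\sigma^{-(d-1)/2}+A_1\log\sigma,\qquad \sigma=\dist(x,y)^2+\tau^2 .
\end{equation}
It satisfies $(\Delta_x+\partial_\tau^2)E=-\delta_{(y,0)}$. The functions $\dist^2$, $A$ and $A_1$ are holomorphic for $(x,y)$ in a complex neighborhood of the diagonal and for small complex $\tau$, and $A$ does not vanish there.

The next lemma passes from real to complex bounds.

\begin{lemma}\label{local}
Let $U'\Subset U$ be neighborhoods of $\overline\Omega$. There are $R,C,p$ such that
\[
|\phi_j(\exp_xiY)|\le C\lambda_j^pe^{\lambda_j|Y|}\|\phi_j\|_{L^2(U)}\qquad(x\in U',\ |Y|<R).
\]
\end{lemma}

\begin{proof}
At $x'=x$, the function $x'\mapsto\dist(x',\exp_xiY)^2$ has value $-|Y|^2$ and gradient $-2iY$. For small $Y$ and $x'$ near $x$, its Hessian is close to twice the metric. Hence
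\[
\re\dist(x',\exp_xiY)^2\ge\tfrac12\dist(x',x)^2-|Y|^2 .
\]
Put $q=(\frac12\dist(x',x)^2+\tau^2)^{1/2}$ and $\epsilon=1/\lambda_j$. Let $\chi$ be a cutoff function of $q$ that equals $1$ for $q\le|Y|+\epsilon$ and $0$ for $q\ge|Y|+2\epsilon$. For real $y$ near $x$,
\[
\phi_j(y)=-\iint E(x',\tau;y)\,[\Delta+\partial_\tau^2,\chi]\big(e^{\lambda_j\tau}\phi_j(x')\big)\,dx'\,d\tau .
\]
Continue this identity along $y=\exp_x(isY)$, $0\le s\le1$. On the support of the commutator we have $\re\sigma\ge q^2-|Y|^2\ge\epsilon^2$ and $\tau\le|Y|+2\epsilon$. The derivatives of $\chi$ and $E$ that occur are thus bounded by powers of $\lambda_j$. Integrating by parts to remove the derivative from $\phi_j$ gives the estimate.
\end{proof}

Near $\Sigma$ we use Fermi coordinates, with $n$ the signed distance, positive outside $\Omega$. The metric is $dn^2+g_n$, and $\partial_ng_n=2\,\mathrm{II}$ at $n=0$. Fix $j$ and write $\lambda=\lambda_j$. Put
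\[
u(n)=(\det g_n/\det g_0)^{1/4}\phi_j(\cdot,n)\in L^2(\Sigma).
\]
Until the end of Section \ref{ext}, norms and inner products without subscripts are those of $L^2(\Sigma)$, and a dot denotes $\partial_n$. The eigenvalue equation becomes
\begin{equation}\label{ode}
\ddot u+Qu=0,\qquad Q=\lambda^2-\Lambda^2-W+nB(n),\qquad u(0)=0,\quad \dot u(0)=\psi .
\end{equation}
Here $\psi=\partial_\nu\phi_j$, $\Lambda=\sqrt{-\Delta_\Sigma}$, and $W$ is a real-analytic function on $\Sigma$. The operator $B(n)$ is a symmetric second-order differential operator with coefficients analytic in all variables. The principal symbol of $B(0)$ is $2\,\mathrm{II}$. Rellich's identity gives
\begin{equation}\label{rellich}
\|\psi\|\le C\lambda
\end{equation}
on any compact manifold with boundary \cite{HT}.

Let $N=\lfloor\Lambda\rfloor+1$, and let $\Pi_k$ be the projection onto $\{N=k\}$. We identify a function of $k$ with the corresponding function of $N$. For a real function $g$ and an operator $T$, write $T_g=e^gTe^{-g}$.

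Fix $r,n_0>0$ so small that Theorem \ref{bdm} applies on $\Sigma$ with radius $r$, and that $u$, $W$ and the coefficients of $B$ are holomorphic on $T^{2r}(\Sigma)\times\{|n|<2n_0\}$ for every $j$. Then $e^{rN}u(n)$ is a smooth $L^2(\Sigma)$-valued function of $n\in[-n_0,n_0]$. This justifies the weighted computations below.

\begin{lemma}\label{schur}
Let $|n|\le n_0$, and let $g:\R\to\R$ have Lipschitz constant $\epsilon\le r/2$. Then
\begin{equation}\label{s1}
\|W_g-W\|\le C\epsilon,\qquad |\langle(B_g-B)v,v\rangle|\le C\epsilon\|Nv\|^2,\qquad \|B_gv\|\le C\|N^2v\| .
\end{equation}
If also $|g'|\le\beta$, where $\log\beta$ has Lipschitz constant at most $r/4$, then
\begin{equation}\label{s2}
|\langle(B_g-B)v,w\rangle|\le C\|\beta^{1/2}N^{3/2}v\|\,\|\beta^{1/2}N^{1/2}w\| .
\end{equation}
The constant $C$ does not depend on $n$, $g$ or $\beta$.
\end{lemma}

\begin{proof}
On boundary values of holomorphic functions on $T^r(\Sigma)$, the operator $B$ acts as a tangential operator of order two. By Theorem \ref{bdm}, $e^{r\Lambda}Be^{-r\Lambda}$ is bounded from $H^2$ to $L^2$. Since $B$ is symmetric, it follows that
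\[
\|\Pi_kB\Pi_l\|\le C\min(k,l)^2e^{-r|k-l|}.
\]
In the same way, $\|\Pi_kW\Pi_l\|\le Ce^{-r|k-l|}$.

The blocks of $T_g-T$ are those of $T$ multiplied by $e^{g(k)-g(l)}-1$. This factor has modulus at most $\epsilon|k-l|e^{r|k-l|/2}$. Under the second hypothesis it also has modulus at most $\sqrt{\beta(k)\beta(l)}\,|k-l|e^{3r|k-l|/4}$. Schur's test now gives all four estimates.
\end{proof}

\section{The extension theorem}\label{ext}

In this section $\Sigma$ is strictly convex. After decreasing $n_0$, there is $\kappa>0$ with $\kappa n_0\le1$ such that
\begin{equation}\label{garding}
B(n)\ge2\kappa N^2-C\qquad(|n|\le n_0).
\end{equation}
In particular,
\begin{equation}\label{qlow}
Q\ge(1-\kappa n)(\lambda^2-\Lambda^2)+\kappa n\lambda^2-C\qquad(0\le n\le n_0).
\end{equation}
Theorem \ref{main} follows from three propositions, which we state before proving them. All constants are independent of $j$, and $\lambda$ is assumed large.

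\begin{proposition}[Decay of the Cauchy data]\label{inner}
There is $\alpha_0>0$ such that $\|e^{\alpha_0(N-\lambda)_+}\psi\|\le\lambda^{C}$.
\end{proposition}

\begin{proposition}[Moving threshold]\label{outer}
Let $\theta(n)=\lambda(1+n^{5/4})$. There is $n_1>0$ such that
\[
\|e^{\alpha_0(N-\theta(n))_+/2}u(n)\|\le\lambda^C\qquad(0\le n\le n_1).
\]
\end{proposition}

\begin{proposition}[Sharp bound]\label{sharp}
After decreasing $n_1$,
\[
\|u(n)\|^2\le C\lambda^{1/3}(n+\lambda^{-2/3})^{-1/2}\qquad(0\le n\le n_1).
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{inner}]
For $-n_0\le n\le0$, let
\[
g=4\alpha_0(1+n/n_0)(N-\lambda)_+,\qquad v=e^gu .
\]
Choose $\alpha_0\le\min(1,r/8,n_0/8)$ so small that \eqref{s1} and \eqref{garding} give $\re\langle B_gv,v\rangle\ge-C\|v\|^2$. Since $n\le0$, we then have
\[
-\re\langle Q_gv,v\rangle\ge\langle(\Lambda^2-\lambda^2-C)v,v\rangle .
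\]
Pair \eqref{ode} with $e^{2g}u$ and integrate by parts. Because $u(0)=0$ and $g(-n_0)=0$,
\[
\int_{-n_0}^0\big(\|\dot v\|^2-\|\dot gv\|^2-\re\langle Q_gv,v\rangle\big)\,dn=-\re\langle\dot u,u\rangle\big|_{n=-n_0}.
\]
The right side is $O(\lambda^3)$ by the trace theorem.

Consider the multiplier $\Lambda^2-\lambda^2-C-\dot g^2$. Where $N\ge\lambda+2$, we have $\Lambda^2-\lambda^2\ge\frac12(N-\lambda)N$ and $\dot g^2\le\frac14(N-\lambda)^2$, so the multiplier is at least $1$. Where $N<\lambda+2$, it is at least $-2\lambda^2$, and $e^g$ is bounded. Since $\int_{-n_0}^0\|u\|^2dn\le1$, we conclude that $\int_{-n_0}^0\|v\|^2dn\le C\lambda^3$.

Let $g_0=\alpha_0(N-\lambda)_+$, so that $g\ge2g_0$ on $[-n_0/2,0]$. On this interval, \eqref{ode} and \eqref{s1} give
\[
\|e^{g_0}\ddot u\|\le C\|(\lambda^2+N^2)e^{g_0}u\|\le C\lambda^2\|v\| .
\]
Thus $e^{g_0}u$ and its second derivative are polynomially bounded in $L^2([-n_0/2,0];L^2(\Sigma))$. The Sobolev inequality in $n$ then bounds $e^{g_0}\dot u(0)$.
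\end{proof}

For the next two proofs, put
\[
\delta=\lambda^{-2/3},\qquad m=n+\delta .
\]
Separating the cases $n\le\delta$ and $n\ge\delta$, we see that
\begin{equation}\label{airy}
n\lambda^2+m^{-2}\ge\tfrac18m\lambda^2,\qquad m\lambda^2\ge\lambda^{4/3}\ge m^{-2}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{outer}]
We will choose a large constant $L$, then a small $n_1$, and then take $\lambda$ large.

\emph{The weight.} Let $\ell(x)=L\log(1+e^{x/L})$. Then $x_+\le\ell(x)\le x_++L$ and $0<\ell'<1$. Both $\log\ell$ and $\log\ell'$ have Lipschitz constant at most $1/L$. From now on, $\ell$ and $\ell'$ are evaluated at $N-\theta(n)$. Assume $n_1^{1/8}\le\alpha_0/2$, and set
\[
g=(\alpha_0-n^{1/8})\ell,\qquad
D=-\dot g=\tfrac54(\alpha_0-n^{1/8})\lambda n^{1/4}\ell'+\tfrac18n^{-7/8}\ell .
\]
For $n>0$, the function $\log D$ has Lipschitz constant at most $1/L$ in $N$. The functions $v=e^gu$ and $w=e^g\dot u$ satisfy
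\[
\dot v=w-Dv,\qquad \dot w=-Q_gv-Dw .
\]

\emph{The energy.} Define
\[
\mu=\big(m\lambda^2+(\lambda+\ell)\ell\big)^{1/2},\qquad S=5(\lambda+\ell)\ell+m^{-2},\qquad K=Q+S .
\]
Since $\Lambda\le N\le\theta+\ell\le2\lambda+\ell$, we have
\begin{equation}\label{mu}
\sqrt m\,N\le2\sqrt m\,(\lambda+\ell)\le C\mu,\qquad \mu\ge1/m,
\end{equation}
and also $\Lambda^2-\lambda^2\le3n^{5/4}\lambda^2+4(\lambda+\ell)\ell$. Suppose that $3n_1^{1/4}\le\kappa/2$. Then \eqref{qlow} and \eqref{airy} give
\[
K\ge\tfrac\kappa2n\lambda^2+m^{-2}-C+(\lambda+\ell)\ell\ge c_0\mu^2,
\]
with $c_0>0$ independent of $L$ and $n_1$. The energy $\mathcal E=\|w\|^2+\langle Kv,v\rangle$ satisfies
\begin{equation}\label{en}
\dot{\mathcal E}=\langle\dot Kv,v\rangle+2\re\langle(S+Q-Q_g)v,w\rangle-2\langle Dw,w\rangle-2\re\langle Kv,Dv\rangle .
\end{equation}

\emph{The dissipative terms.} Put $\tilde v=D^{1/2}v$ and $\tilde w=D^{1/2}w$. Apply \eqref{s1} with the weight $\frac12\log D$. Together with \eqref{mu}, this gives
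\begin{align*}
\re\langle Kv,Dv\rangle&=\re\langle D^{1/2}KD^{-1/2}\tilde v,\tilde v\rangle\\
&\ge c_0\|\mu\tilde v\|^2-\frac CL\big(n\|N\tilde v\|^2+\|\tilde v\|^2\big)\ge\frac{c_0}2\|\mu\tilde v\|^2
\end{align*}
when $L$ is large. Fix such an $L\ge4/r$. The last two terms of \eqref{en} then sum to at most
\begin{equation}\label{diss}
-2\|\tilde w\|^2-c_0\|\mu\tilde v\|^2 .
\end{equation}

\emph{The other terms.} Since $\dot S\le0$, we have $\dot K\le CN^2\le C\mu^2/m$. So the first term of \eqref{en} is at most $C\mathcal E/m$. In the second term,
\[
S+Q-Q_g=\big(m^{-2}+W_g-W\big)+5(\lambda+\ell)\ell-n(B_g-B).
\]
The first part contributes at most $Cm^{-2}\|v\|\|w\|\le C\mathcal E/m$, because $\mu\ge1/m$. For the other two parts, the formula for $D$ and \eqref{mu} give
\[
(\lambda+\ell)\ell\le Cn^{3/8}D\mu,\qquad \sqrt n\,N\ell'\le Cn^{1/4}D .
\]
By the first inequality, the second part contributes at most $Cn^{3/8}\|\mu\tilde v\|\|\tilde w\|$. By \eqref{s2} with $\beta=\ell'$, the third part contributes at most
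\[
C\big\|(\sqrt n\,N\ell')^{1/2}\sqrt n\,Nv\big\|\,\big\|(\sqrt n\,N\ell')^{1/2}w\big\|
\le Cn^{1/4}\|\mu\tilde v\|\|\tilde w\| .
\]
If $n_1$ is small, both contributions are absorbed by \eqref{diss}.

We have shown that $\dot{\mathcal E}\le C\mathcal E/m$ on $(0,n_1]$. The energy is continuous at $0$, so $\mathcal E(n)\le(m/\delta)^C\mathcal E(0)$. Finally, $\mathcal E(0)=\|e^{g(0)}\psi\|^2$ is polynomially bounded by Proposition \ref{inner}. Since $g\ge\alpha_0(N-\theta)_+/2$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Write $\varepsilon_\lambda$ for any quantity that is $O(\lambda^{-k})$ for every $k$, uniformly in $n$. By Proposition \ref{outer}, the part of $Nu$ on which $N>\theta+\lambda^{1/6}$ has norm $\varepsilon_\lambda$. Moreover,
\[
\theta+\lambda^{1/6}=\lambda(1+n^{5/4}+\delta^{5/4})\le\lambda(1+m^{5/4}).
\]
Therefore
\begin{equation}\label{loc}
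\|\Lambda u\|^2\le\|Nu\|^2\le(1+3m^{5/4})\lambda^2\|u\|^2+\varepsilon_\lambda .
\end{equation}
Consider
\[
I=m^{-1/2}\Big(\|\dot u\|^2+\langle Qu,u\rangle+\frac1{2m}\re\langle\dot u,u\rangle+\frac3{8m^2}\|u\|^2\Big).
\]
The three terms in the bracket that do not involve $Q$ sum to at least $\frac5{16}m^{-2}\|u\|^2$. By \eqref{qlow} and \eqref{loc},
\[
\langle Qu,u\rangle\ge\big((\kappa n-3m^{5/4})\lambda^2-C\big)\|u\|^2-\varepsilon_\lambda .
\]
Using \eqref{airy} and decreasing $n_1$, we obtain
\begin{equation}\label{ilow}
I+1\ge c\,m^{1/2}\lambda^2\|u\|^2 .
\end{equation}

Now differentiate $I$ and use \eqref{ode}. The terms containing $\dot u$ cancel, and
\[
\dot I=m^{-3/2}\langle(m\dot Q-Q)u,u\rangle-\tfrac{15}{16}m^{-7/2}\|u\|^2 .
\]
Here $m\dot Q-Q=\delta B+mn\dot B+\Lambda^2-\lambda^2+W$. By \eqref{loc} and \eqref{ilow},
\[
\dot I\le Cm^{-3/2}(\delta+m^{5/4})\lambda^2\|u\|^2+\varepsilon_\lambda\le C(\delta m^{-2}+m^{-3/4})(I+2).
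\]
The integral of $\delta m^{-2}+m^{-3/4}$ over $[0,n_1]$ is bounded independently of $\lambda$. By \eqref{rellich}, $I(0)=\delta^{-1/2}\|\psi\|^2\le C\lambda^{7/3}$. Gronwall's inequality gives $I\le C\lambda^{7/3}$ on $[0,n_1]$, and \eqref{ilow} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Integrating the bound of Proposition \ref{sharp} in $n$ gives \eqref{sixth} on the $n_1$-neighborhood of $\Omega$. Lemma \ref{local} then gives \eqref{tube} on a slightly smaller neighborhood.

By Theorem \ref{bdm} and the Sobolev inequality, $|\Pi_k\psi|\le Ck^pe^{k|Y|}\|\Pi_k\psi\|$ at the point $\exp_xiY$ of a small tube over $\Sigma$. (For uniformity as $Y\to0$, use the proof of Lemma \ref{local} on $\Sigma$, or Fourier series if $d=2$.) Summing over $k$ with Proposition \ref{inner} gives the bound on $\psi$, provided $R\le\alpha_0/2$.
\end{proof}

\section{The characterization theorem}

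\subsection{Complex geodesics and the boundary}

We now drop the convexity assumption. A unit-speed geodesic $\gamma$ continues holomorphically to small complex times, with
\[
\gamma(s)=\exp_{\gamma(\re s)}\big(i(\im s)\gamma'(\re s)\big).
\]

\begin{proposition}\label{nozero}
Assume \textup{(e)}. There is $s_0>0$ with the following property. If $\gamma$ is a unit-speed geodesic with $\gamma(0)\in\Omega$, and if $|s|<s_0$ and $\im s>0$, then $\phi_j(\gamma(s))\ne0$ for some $j$.
\end{proposition}

The point is that $s_0$ does not depend on the distance from $\gamma(0)$ to $\Sigma$.

\begin{proof}
Let $x_0=\gamma(0)$. By (e) and Lemma \ref{local}, we can choose $s_0$, independent of $\gamma$, such that
\[
|\phi_j(\gamma(s))|\le e^{\lambda_j|\im s|+o(\lambda_j)}\qquad(|s|<s_0).
\]
We also require that the coefficients in \eqref{had} be defined at $(\gamma(s),\tau;x_0)$ for $|s|<s_0$ and $|\tau|<2s_0$.

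The Green function of the cylinder $\Omega\times\R$ with pole $(x_0,0)$ is given for $\tau>0$ by
\[
\mathcal G(x,\tau)=\sum_j\frac{e^{-\lambda_j\tau}}{2\lambda_j}\phi_j(x)\phi_j(x_0).
\]
The series for $\mathcal G(\gamma(s),\tau)$ converges to a holomorphic function on the convex region $\re\tau>|\im s|$. The function $E(\gamma(s),\tau;x_0)$ is holomorphic there too, since $\sigma=(\tau+is)(\tau-is)$ and both factors have positive real part. Let $H$ be the upper half of the disk $|s|<s_0$. Then
\[
\Psi(\zeta,s)=\mathcal G(\gamma(s),\zeta-is)-E(\gamma(s),\zeta-is;x_0)
\]
is holomorphic for $s\in H$, $\re\zeta>0$ and $|\zeta|<s_0$.

The difference $\mathcal G-E$ is harmonic near $(x_0,0)$, so it is holomorphic in a complex neighborhood of that point. Hence there are $a\in(0,s_0/3)$ and a closed disk $H'\subset H$ near $0$ such that $\Psi$ extends holomorphically to a neighborhood of $\{|\zeta|\le3a\}\times H'$. Expand
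\[
\Psi(\zeta,s)=\sum_kb_k(s)(\zeta-a)^k .
\]
The $b_k$ are holomorphic on $H$. Cauchy's estimates give $\limsup|b_k|^{1/k}\le1/a$ locally uniformly on $H$, and $\limsup|b_k|^{1/k}\le1/(2a)$ uniformly on $H'$. By the two-constants theorem, $\limsup|b_k(s)|^{1/k}<1/a$ at every $s\in H$.

Thus for each $s\in H$, the function $\Psi(\zeta,s)$ stays bounded as $\zeta\downarrow0$. But $\sigma=\zeta(\zeta-2is)$ tends to $0$, so $E$ is unbounded by \eqref{had}. Consequently $\mathcal G(\gamma(s),\cdot)$ is not identically zero.
\end{proof}

\begin{proposition}\label{converse}
Assume \textup{(e)}. If $v$ is a unit vector tangent to $\Sigma$ with $\mathrm{II}(v,v)\le0$, then the geodesic of $M$ with initial velocity $v$ lies in $\Sigma$ for small times.
\end{proposition}

\begin{proof}
Call this geodesic $\gamma_0$, and suppose that the conclusion fails. Then $n(\gamma_0(s))=cs^k+O(s^{k+1})$ with $c\ne0$ real. The coefficient of $s^2$ is $\frac12\mathrm{II}(v,v)$. So either $k\ge3$, or $k=2$ and $c<0$. In both cases $cs^k-1$ has a root in the upper half-plane.

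Transport $v$ parallel to itself a distance $\epsilon$ along the inward normal, and let $\gamma_\epsilon$ be the resulting geodesic. Then $n(\gamma_\epsilon(s))=n(\gamma_0(s))-\epsilon+O(\epsilon|s|)$. Hence, locally uniformly in $s\in\mathbb C$,
\[
\epsilon^{-1}n\big(\gamma_\epsilon(\epsilon^{1/k}s)\big)\longrightarrow cs^k-1\qquad(\epsilon\downarrow0).
\]
By Hurwitz's theorem there are $s_\epsilon\to0$ with $\im s_\epsilon>0$ and $n(\gamma_\epsilon(s_\epsilon))=0$. Every $\phi_j$ vanishes on the complex hypersurface $\{n=0\}$ in a fixed neighborhood of $\gamma_0(0)$. This contradicts Proposition \ref{nozero}.
\end{proof}

\subsection{Real plane waves}

In $\R^d$, the outgoing fundamental solution of $\Delta+\lambda^2$ is given by Hankel's integral \cite{W}:
\begin{equation}\label{hankel}
\Phi_\lambda(x)=c_d\lambda^{d-2}\int_{1+i\infty}^1e^{i\lambda|x|s}(1-s^2)^{(d-3)/2}\,ds .
\end{equation}
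Let $\Xi(z)=\pi^{-1/2}\int_{-\infty}^ze^{-s^2}ds$.

\begin{lemma}\label{plane}
For each $\epsilon>0$ there are $c,C>0$ such that, whenever $|e|=1$, $e\cdot x\ge\epsilon$, $|x|\le1/\epsilon$ and $\lambda\ge1$,
\[
\Big|\Phi_\lambda(x)-\frac{c_d\lambda^{d-2}}{|S^{d-2}|}\int_{S^{d-1}}e^{i\lambda x\cdot\omega}\,\Xi(\sqrt\lambda\,e\cdot\omega)\,d\omega\Big|\le Ce^{-c\lambda}.
\]
\end{lemma}

\begin{proof}
Integration along horizontal lines shows that $|\Xi(z)|\le e^{-\re z^2}$ for $\re z\le0$, and that $|1-\Xi(z)|\le e^{-\re z^2}$ for $\re z\ge0$.

Write $\omega=s\,x/|x|+\sqrt{1-s^2}\,\vartheta$, with $\vartheta\in S^{d-2}$ orthogonal to $x$. The integral in the lemma becomes
\[
\int_{S^{d-2}}\int_{-1}^1e^{i\lambda|x|s}\,\Xi(\sqrt\lambda\,e\cdot\omega)(1-s^2)^{(d-3)/2}\,ds\,d\vartheta .
\]
Put $a=e\cdot x/|x|$, so that $a\ge\epsilon^2$. Choose $\eta>0$, depending only on $\epsilon$, such that $|e\cdot\omega\mp a|\le a/4$ for all complex $s$ with $|s\mp1|\le\eta$. The factor $\Xi$ is then $1+O(e^{-c\lambda})$ in the disk about $1$, and $O(e^{-c\lambda})$ in the disk about $-1$.

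Replace $[-1,1]$ by the path through $-1$, $-1+i\beta$, $1+i\beta$, $1$, where $0<\beta<\eta/2$. On the horizontal side we have $|e^{i\lambda|x|s}|\le e^{-\lambda\epsilon\beta}$. On its part outside the two disks, $|\im(e\cdot\omega)|\le C_\eta\beta$, so that $|\Xi|\le2e^{C_\eta^2\lambda\beta^2}$. For small $\beta$, the horizontal and left sides therefore contribute $O(e^{-c\lambda})$. The right side gives the integral in \eqref{hankel}, up to an error of the same kind.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{char}]
Proposition \ref{converse} shows that (e) implies (a). We show that (a) implies each remaining condition, and that each of these implies (e). For (d), this is Theorem \ref{main}.

\emph{Condition} (b). Assume (a). By \eqref{tube} and the Cauchy--Schwarz inequality,
\[
|F(\exp_xiY)|^2\le Ce^{|Y|^2/t}\|f\|_{L^2(\Omega)}^2\sum_j\lambda_j^{2p}e^{-t(\lambda_j-|Y|/t)^2}.
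\]
By Weyl's law, the sum is bounded by a constant times a power of $1/t$. This proves (b). Conversely, taking $f=\phi_j$, $t=\lambda_j^{-2}$ and $Y=0$ in (b) gives a polynomial bound for $\phi_j$ on $U$.

\emph{Condition} (c). Under (a), the eigenfunction series of $e^{-r\sqrt{-\Delta}}f$ converges locally uniformly on $T^r(U)$, by \eqref{tube}. Conversely, assume (c). By the closed graph theorem, the map from $f$ to the extension is continuous into the space of holomorphic functions on $T^r(U)$. For fixed $U'\Subset U$, this gives $\sup_{U'}|\phi_j|\le C_re^{r\lambda_j}$ for every small $r$, which is (e).

\emph{Condition} (f). Assume (a) and $M=\R^d$. Then $\Omega$ is connected and locally convex, hence convex. Take $\chi\in C_c^\infty(U)$ equal to $1$ near $\overline\Omega$. For $x\in\Omega$,
\[
\phi_j(x)=\int\Phi_{\lambda_j}(x-y)\,\big([\Delta,\chi]\phi_j\big)(y)\,dy .
\]
The source $[\Delta,\chi]\phi_j$ is polynomially bounded in $L^1$, by \eqref{sixth} and interior elliptic estimates. It is supported at distance at least some $\epsilon>0$ from $\Omega$. For $y$ in its support, let $e$ be the unit vector pointing from $y$ to the nearest point of $\overline\Omega$. By convexity, $e\cdot(x-y)\ge\epsilon$ for all $x\in\Omega$. Applying Lemma \ref{plane} and integrating in $y$ gives (f).

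Conversely, assume (f), and let $w_j$ be the difference estimated there. By \eqref{apriori}, $|w_j|\le Ce^{C\lambda_j}$ on a fixed complex disk $|n|<n_0$ in each normal line to $\Sigma$. On the segment $(-n_0,0]$ we have $|w_j|\le Ce^{-c\lambda_j}$. The harmonic measure of this segment in the slit disk tends to $1$ as $n\to0$. By the two-constants theorem, the $w_j$ are uniformly bounded on a fixed real neighborhood of $\overline\Omega$. The plane wave integrals are $O(\lambda_j^p)$ on all of $\R^d$, so (e) holds.
\end{proof}

\section{The inversion and isometry formulas}\label{sb}

Now let $M$ be flat, or locally isometric to a symmetric space $G/K$ with $G$ complex. As in \cite{HM}, let $\rho$ be half the sum of the positive restricted roots with multiplicity. Let $j$ be the Jacobian of the exponential map, and let $j^{\mathrm c}(Y)^{1/2}$ be the continuation of $j^{1/2}$ to $iY$. In the flat case, $j=1$ and $\rho=0$.

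Call $F$ \emph{admissible} if it is holomorphic near $\overline\Omega$ and $\Delta^kF|_\Sigma=0$ for all $k\ge0$. By \eqref{apriori}, $e^{t\Delta/2}f$ is admissible for every $f\in L^2(\Omega)$. Put
\[
d\mu_t(Y)=e^{t|\rho|^2}j^{\mathrm c}(2Y)^{1/2}\frac{e^{-|Y|^2/t}}{(\pi t)^{d/2}}\,dY .
\]
For admissible $F$ and small $R$, define
\begin{align*}
A_F(R)(x)&=e^{t|\rho|^2/2}\int_{|Y|\le R}F(\exp_xiY)\,j^{\mathrm c}(Y)^{1/2}\frac{e^{-|Y|^2/2t}}{(2\pi t)^{d/2}}\,dY,\\
G_F(R)&=\int_\Omega\int_{|Y|\le R}|F(\exp_xiY)|^2\,d\mu_t(Y)\,dx\\
&\quad+i\int_\Sigma\int_{|Y|\le R}\int_0^1\langle Y,\nu\rangle\,\overline{F(\exp_xiuY)}\,F(\exp_xi(2-u)Y)\,du\,d\mu_t(Y)\,dx .
\end{align*}
In all three integrals $Y$ ranges over a ball in $T_xM$.

The first three parts of the next theorem adapt \cite{HM} directly and need no convexity. The fourth is a Paley--Wiener theorem for Dirichlet expansions, and it depends on Theorem \ref{main}.

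\begin{theorem}\label{formulas}
Fix $t>0$.

The \textbf{inversion formula}. If $F=e^{t\Delta/2}f$, then $A_F$ continues to a weakly analytic $L^2(\Omega)$-valued function on $(0,\infty)$, and $A_F(R)\to f$ as $R\to\infty$.

The \textbf{isometry formula}. If $F=e^{t\Delta/2}f$, then $G_F$ continues analytically to $(0,\infty)$, and $G_F(R)\to\|f\|_{L^2(\Omega)}^2$.

The \textbf{surjectivity theorem}. If $F$ is admissible and $G_F$ continues analytically to $(0,\infty)$ with a finite limit, then $F=e^{t\Delta/2}f$ for a unique $f\in L^2(\Omega)$.

The \textbf{Paley--Wiener theorem}. Suppose that $\Sigma$ is strictly convex, let $U$ be as in Theorem \ref{main}, and let $r>0$ be small. A function $F=\sum a_j\phi_j$ in $L^2(\Omega)$ is admissible and holomorphic on $T^r(U)$ if and only if $\limsup\lambda_j^{-1}\log|a_j|\le-r$.
\end{theorem}

\begin{proof}
We use the intertwining formula recalled in \cite[Sec.~3]{HM}. For functions invariant under the local isotropy group of $x$, it says that the map $F\mapsto j^{1/2}\,F\circ\exp_x$ carries $\Delta+|\rho|^2$ to the Euclidean Laplacian of $T_xM$. Average $F$ over the isotropy group and apply Pizzetti's expansion of spherical means. This gives
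\[
\mathcal M_sF(x):=\operatorname*{avg}_{|Y|=s}F(\exp_xiY)\,j^{\mathrm c}(Y)^{1/2}
=\sum_{k\ge0}c_ks^{2k}(-\Delta-|\rho|^2)^kF(x),
\]
where $c_k>0$ is the average of $y_1^{2k}/(2k)!$ over the unit sphere. The series converges uniformly on $\overline\Omega$ for small $s$. If $F$ is holomorphic on $T^r(U)$ and $r<\dist(\Omega,\partial U)$, it converges for all $s<r$.

Let $F=\sum a_j\phi_j$ be admissible, and put $\xi_j=(\lambda_j^2-|\rho|^2)^{1/2}$. Green's formula applies to each term of the series and produces no boundary contribution. Hence
\begin{equation}\label{mult}
\langle\mathcal M_sF,\phi_j\rangle_{L^2(\Omega)}=a_j\operatorname*{avg}_{|Y|=s}e^{\xi_jy_1}.
\end{equation}
The average on the right is $e^{s\lambda_j+o(\lambda_j)}$. This proves the ``only if'' half of the Paley--Wiener theorem. The ``if'' half follows from \eqref{tube}.

By \eqref{mult}, the $j$th coefficient of $A_F(R)$ is
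\[
a_je^{t|\rho|^2/2}\int_{|Y|\le R}e^{\xi_jy_1}\frac{e^{-|Y|^2/2t}}{(2\pi t)^{d/2}}\,dY .
\]
If $F=e^{t\Delta/2}f$, the Gaussian decay of $a_j$ makes the resulting series entire in $R$. The factor multiplying $a_j$ tends to $e^{t\lambda_j^2/2}$ as $R\to\infty$. It is positive and increasing, except for the finitely many $j$ with $\lambda_j<|\rho|$. Dominated convergence gives the inversion formula.

For the isometry formula, we redo the holomorphic change of variable of \cite{HM} with a boundary. Fix a small $s>0$. For a unit vector $v$ with geodesic $\gamma_v$, let
\[
h_z(v)=\overline{F(\gamma_v(\bar z))}\,F(\gamma_v(z+2is))\,j^{\mathrm c}(2sv)^{1/2}.
\]
This is holomorphic in $z$. The last factor is invariant under the geodesic flow, so $\partial_zh_z$ is the derivative of $h_z$ along that flow. The flow preserves Liouville measure, and the divergence theorem gives
\[
\partial_z\int_\Omega\int_{|v|=1}h_z\,dv\,dx=\int_\Sigma\int_{|v|=1}\langle v,\nu\rangle h_z\,dv\,dx .
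\]
Integrate from $z=-is$ to $z=0$, and then over $s$ against the Gaussian. Using \eqref{mult}, we get
\begin{align}
G_F(R)&=\int_\Omega\overline{F(x)}\int_{|Y|\le R}F(\exp_x2iY)\,d\mu_t(Y)\,dx\nonumber\\
&=e^{t|\rho|^2}\sum_j|a_j|^2\int_{|Y|\le R}e^{2\xi_jy_1}\frac{e^{-|Y|^2/t}}{(\pi t)^{d/2}}\,dY .\label{gsum}
\end{align}
As $R\to\infty$, the last expression tends to $\sum|a_j|^2e^{t\lambda_j^2}$, by monotone convergence outside finitely many terms. If $F=e^{t\Delta/2}f$, it is entire in $R$ and this limit is $\|f\|_{L^2(\Omega)}^2$.

For surjectivity, remove from \eqref{gsum} the finitely many terms with $\lambda_j<|\rho|$, which are entire in $R$. The derivative of what remains is $R^{d-1}e^{-R^2/t}$ times a power series with nonnegative coefficients. If $G_F$ continues along the positive axis, Pringsheim's theorem shows that this power series is entire. So \eqref{gsum} holds for all $R$, and a finite limit gives $\sum|a_j|^2e^{t\lambda_j^2}<\infty$. The required function is $f=\sum a_je^{t\lambda_j^2/2}\phi_j$.
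\end{proof}

\end{document}
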